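\documentclass[12pt,fleqn]{amsart}

\usepackage{enumerate}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\con}{\mathfrak c}
\newcommand{\vf}{\varphi}
\newcommand{\Seq}{\mathrm{Seq}}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator*{\Lim}{Lim}

\begin{document}

\title[The separable complemented subspace problem]
{The separable complemented subspace problem:\\ Counterexamples in $C(\omega^{\omega^2})$ and in $L_1$}
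\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $C[0,1]$ has continuum many pairwise non-isomorphic complemented subspaces, none of them isomorphic to a $C(K)$-space or to any other Banach lattice. Such subspaces exist already in $C(\omega^{\omega^2})$, the smallest separable $C(K)$-space where this can happen. The method also yields an infinite-dimensional complemented subspace of $L_1[0,1]$ isomorphic neither to $\ell_1$ nor to $L_1[0,1]$.
\end{abstract}

\maketitle

\section{Introduction}

Following \cite{PS23}, we use the name \emph{$C$-space} for a real Banach space isomorphic to $C(K)$ for some compact Hausdorff $K$. Pe\l czy\'nski \cite[p.~210]{Pe60} asked whether all complemented subspaces of $C$-spaces are $C$-spaces. Plebanek and Salguero-Alarc\'on \cite{PS23} showed that they are not. Later de Hevia, Mart\'{\i}nez-Cervantes, Salguero-Alarc\'on and Tradacete \cite{HMST} proved that the space from \cite{PS23} is not even isomorphic to a Banach lattice. That space is built by an induction of length $\con$ and is non-separable, so it does not settle the classical case of the question.

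\begin{problem}\label{csp}
Is every complemented subspace of $C[0,1]$ a $C$-space?
\end{problem}

The conjectured answer was positive. The problem is discussed by Rosenthal \cite[Section 5]{Ro03} and is listed as open in the recent survey \cite{HT}. Write $C(\alpha)$ for the space of continuous functions on the ordinal interval $[0,\alpha]$. An infinite-dimensional complemented subspace $X$ of $C[0,1]$ is known to be a $C$-space in the following cases.

\begin{enumerate}
\item If $X^\ast$ is not separable, then $X\simeq C[0,1]$, by Rosenthal \cite{Ro72}.
\item If $X$ is isomorphic to a complemented subspace of $c_0$, then $X\simeq c_0$, by Pe\l czy\'nski \cite{Pe60}.
\item If $X$ is isomorphic to a complemented subspace of $C(\omega^\omega)$, then $X\simeq c_0$ or $X\simeq C(\omega^\omega)$, by Benyamini \cite{Be78}.
\item If $X$ is $1$-complemented in some $C(K)$, then $X$ is a $C$-space, by Benyamini \cite{Be73}; see also \cite[Section 5]{Ro03}.
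\end{enumerate}

In the isomorphic classification of separable $C$-spaces, $c_0$ and $C(\omega^\omega)$ are followed by $C(\omega^{\omega^2})$. We answer Problem \ref{csp} in the negative by finding counterexamples inside this very space.

\begin{theorem}\label{main}
Let $L=[0,\omega^{\omega^2}]$. To every infinite set $A\sub\omega$ one can assign a closed subspace $X_A$ of $C(L)$ so that
\begin{enumerate}[(i)]
\item $X_A$ is the range of a projection of norm at most $54$, and $C(L)\simeq C(L)\oplus X_A$;
\item $C(L)$ does not embed into $X_A$, and $X_A$ does not embed into $C(\omega^\omega)$;
\item $X_A$ is not a $C$-space, and it is not isomorphic to any Banach lattice;
\item $X_A$ does not embed into $X_B$ whenever $A\sm B$ is infinite.
\end{enumerate}
\end{theorem}

Together with (3), this decides the complemented subspace problem for every separable $C(K)$.

\begin{corollary}\label{dichotomy}
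Let $K$ be a metrizable compact space.
\begin{enumerate}[(a)]
\item If $K^{(\omega^2)}=\emptyset$, then every complemented subspace of $C(K)$ is a $C$-space.
\item If $K^{(\omega^2)}\neq\emptyset$, in particular if $K=[0,1]$, then $C(K)$ has $\con$ many complemented subspaces, none of which embeds into another one or is isomorphic to a Banach lattice.
\end{enumerate}
\end{corollary}

The number $\con$ is the largest possible, since a separable space has at most $\con$ closed subspaces. The example of \cite{PS23} is $1$-complemented; by (4), no separable example can share this feature. We do not determine how small the norm of the projection can be.

The idea of the proof is the following. A semigroup $(T_t)$ of contractions on a Banach space $E$ gives rise to a projection on $c_0(E)$ each of whose coordinates factors through some $T_t$ with $t>0$ (Section \ref{fr}). The range of this projection therefore inherits smallness properties of the operators $T_t$, although they are far from being projections themselves. We measure smallness by means of weakly null trees (Section \ref{trees}). In Section \ref{semi} we define a Markov semigroup on a countable compactum whose operators are small enough to keep $C(L)$ out of the range, but large enough to keep the range out of $C(\omega^\omega)$. Theorem \ref{main} is obtained in Section \ref{final} by using all finite powers of this semigroup at once.

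The same projection acts on $\ell_1(E)$. In Section \ref{lone} we use it to answer the companion question from \cite[p.~210]{Pe60}, also listed as open in \cite{HT}: a complemented subspace of $L_1[0,1]$ need not be isomorphic to an $L_1$-space.

\section{Preliminaries}

Operators are bounded and linear, and embeddings are isomorphic embeddings. We write $K^{(\alpha)}$ for the $\alpha$-th derived set of a compact space $K$. If $K$ is countable, the \emph{rank} of $x\in K$ is the largest $\alpha$ with $x\in K^{(\alpha)}$.

\subsection{Separable $C$-spaces}
We use three classical theorems on an infinite metrizable compactum $K$, see \cite{Ro03}.
\begin{enumerate}[--]
\item (Milutin) If $K$ is uncountable, then $C(K)\simeq C[0,1]$.
\item (Bessaga and Pe\l czy\'nski) If $K$ is countable and $K^{(\omega^\alpha)}\neq\emptyset=K^{(\omega^{\alpha+1})}$, then $C(K)\simeq C(\omega^{\omega^\alpha})$.
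\item (Mazurkiewicz and Sierpi\'nski) If $K^{(\beta)}$ is a singleton, then $K$ is homeomorphic to $[0,\omega^\beta]$.
\end{enumerate}

\begin{lemma}\label{p:1}
Let $K$ be a metrizable compactum. If $K^{(\omega^2)}=\emptyset$, then $C(K)$ is isomorphic to a complemented subspace of $C(\omega^\omega)$. Otherwise $C(K)$ contains a complemented copy of $C(\omega^{\omega^2})$.
\end{lemma}

\begin{proof}
In the first case $C(K)$ is finite-dimensional or isomorphic to $C(\omega)$ or $C(\omega^\omega)$. In the second case $C(K)\simeq C(K')$, where $K'$ is either $[0,\omega^{\omega^\alpha}]$ with $\alpha\ge2$ or the disjoint union of $[0,1]$ and $[0,\omega^{\omega^2}]$. Either way, $[0,\omega^{\omega^2}]$ is clopen in $K'$.
\end{proof}

The assertions on Banach lattices will follow from \cite[Corollaries 2.3 and 2.4]{HMST}, which read as follows.

\begin{theorem}\label{p:2}
Let $X$ be a Banach space isomorphic to a Banach lattice. If $X$ is separable and complemented in some $C(K)$, then $X$ is a $C$-space. If $X$ is complemented in an $L_1$-space, then $X$ is isomorphic to an $L_1$-space.
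\end{theorem}

\subsection{$c_0$-sums}
For a $c_0$-sum $W=(\bigoplus_{\gamma\in\Gamma}W_\gamma)_{c_0}$ we denote by $\pi_\gamma\colon W\to W_\gamma$ the coordinate maps, and by $\pi_F$ the projection onto the coordinates from a finite set $F\sub\Gamma$. We need the following form of the gliding hump argument.

\begin{lemma}\label{hump}
Let $c>0$ and let $H_1,\ldots,H_N$ be nonempty subsets of $c\cdot B_W$. Suppose that $\inf_{w\in H_r}\|\pi_Fw\|=0$ for every $r\le N$ and every finite $F\sub\Gamma$. Then there are $w_r\in H_r$ with $\|w_1+\ldots+w_N\|\le 2c$.
\end{lemma}

\begin{proof}
Choose inductively $w_r\in H_r$ and finite sets $\emptyset=F_0\sub F_1\sub\ldots\sub F_N$ so that $\|\pi_{F_{r-1}}w_r\|<c/N$ and $\|w_r-\pi_{F_r}w_r\|<c/N$. A given $\gamma$ lies in $F_r\sm F_{r-1}$ for at most one $r$, and $\|\pi_\gamma w_r\|<c/N$ for all the other $r$.
\end{proof}

\subsection{Semigroups}\label{p:semi}
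By a \emph{semigroup} on a Banach space $E$ we mean a family $(T_t)_{t\ge0}$ of operators on $E$ of norm at most one such that $T_0=I$, $T_{t+u}=T_tT_u$, and $t\mapsto T_tf$ is continuous for every $f\in E$. Integrals of $T_t$ are taken in the strong operator topology.

An operator $T$ on $C(K)$ is \emph{Markov} if it is positive and $T1=1$. Let $(T_t)$ be a semigroup of Markov operators on $C(K)$, and consider the probability measures $\mu^t_x=T_t^\ast\delta_x$. For $N\ge1$ and $f\in C(K^N)$ put
\[T_t^{(N)}f(x_1,\ldots,x_N)=\int f\;{\rm d}(\mu^t_{x_1}\otimes\cdots\otimes\mu^t_{x_N}).\]
Then $T_t^{(N)}(f_1\otimes\cdots\otimes f_N)=T_tf_1\otimes\cdots\otimes T_tf_N$. Such products span a dense subspace, so $(T^{(N)}_t)$ is a semigroup of Markov operators on $C(K^N)$.

\section{The framework}\label{fr}

Fix a semigroup $(T_t)$ on a Banach space $E$. Put $S_{-1}=0$ and, for $i,j\in\omega$,
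\begin{equation}\label{eq:S}
S_j=4^j\int_{4^{-j}}^{2\cdot4^{-j}}T_t\;{\rm d}t,\qquad P_{ij}=2^{i-j}(S_i-S_{i-1})(S_j+S_{j-1}).
\end{equation}
The operators $S_j$ commute, have norm at most one and converge strongly to $I$.

The next proposition is a version of a classical fact from interpolation theory: H\"older and Besov spaces, including those defined by a semigroup, are retracts of vector-valued sequence spaces; compare \cite[Chapter 6]{BL76}. The telescoping sum in the proof is a Calder\'on reproducing formula with kernels supported in a half-line, of the kind used by Rychkov \cite{Ry99}. For us the essential point is (ii).

\begin{proposition}\label{proj}
Let $Z$ be either $c_0(E)$ or $\ell_1(E)$.
\begin{enumerate}[(i)]
\item The formula $(Pg)_i=\sum_jP_{ij}g_j$ defines a projection $P$ on $Z$ with $\|P\|\le27$.
\item For every $i\in\omega$ there is an operator $G_i\colon Z\to E$ such that $g_i=T_{4^{-i}}G_ig$ for all $g\in P[Z]$.
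\item There is an operator $J\colon E\to P[Z]$ such that $\|J\|\le27$ and $(Jf)_0=S_0^2f$ for all $f\in E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Writing $h=4^{-j}$ we have
\[(T_t-I)S_j=4^j\Big(\int_{2h}^{2h+t}T_u\;{\rm d}u-\int_h^{h+t}T_u\;{\rm d}u\Big),\]
so $\|(T_t-I)S_j\|\le2\cdot4^jt$. Averaging over $t\in[4^{-i},2\cdot4^{-i}]$ gives $\|(S_i-I)S_j\|\le3\cdot4^{j-i}$ for $i,j\ge0$, and this is trivially true for $j=-1$. Hence for $i>j\ge0$
\[\|P_{ij}\|\le2^{i-j}\cdot3\,(4^{-i}+4^{1-i})(4^j+4^{j-1})\le19\cdot2^{j-i}.\]
For $i\le j$ we simply have $\|P_{ij}\|\le4\cdot2^{i-j}$. Thus every row and every column of the matrix $(\|P_{ij}\|)$ has sum at most $19+8=27$. It follows that $P$ has norm at most $27$ on $\ell_1(E)$ and on $\ell_\infty(E)$. It also preserves $c_0(E)$, which is the closure of $\ell_1(E)$ in $\ell_\infty(E)$.

Next,
\[\sum_{k=0}^nP_{ik}P_{kj}=P_{ij}\sum_{k=0}^n(S_k^2-S_{k-1}^2)=P_{ij}S_n^2\longrightarrow P_{ij}\]
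strongly as $n\to\infty$. So $P^2g=Pg$ for finitely supported $g$, and hence for all $g\in Z$. This proves (i).

The integrals defining $S_i$ and $S_{i-1}$ involve only $t\ge4^{-i}$. Therefore $S_i-S_{i-1}=T_{4^{-i}}Q_i$ for some operator $Q_i$, and (ii) holds with
\[G_ig=2^iQ_i\sum_j2^{-j}(S_j+S_{j-1})g_j.\]
For (iii) put $Jf=P(f,0,0,\ldots)$ and note that $P_{00}=S_0^2$.
\end{proof}

\section{Weakly null trees}\label{trees}

Let $\Seq_n$ be the set of strictly increasing sequences $s=(s_1,\ldots,s_n)$ in $\omega$. We write $s|p$ for the initial segment of $s$ of length $p$, and $s\cat l$ for $s$ followed by $l$. Fix a free ultrafilter $\cU$ on $\omega$. For a bounded real function $h$ on $\Seq_n$ put
\[\Lim_sh(s)=\lim_{s_1\to\cU}\cdots\lim_{s_n\to\cU}h(s_1,\ldots,s_n).\]
This operation is linear and monotone, it commutes with finite maxima, and $\inf h\le\Lim_sh(s)$.

\begin{definition}
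An \emph{$n$-tree} in a Banach space $Y$ is a family $(y_u)$ in $B_Y$, indexed by $\Seq_1\cup\ldots\cup\Seq_n$, such that $y_{u\cat l}\to0$ weakly as $l\to\infty$ whenever $u\in\Seq_p$ and $0\le p<n$. For an operator $U$ defined on $Y$ we put
\[a_n(U)=\sup\Big\{\Lim_s\Big\|U\sum_{p=1}^ny_{s|p}\Big\|\colon(y_u)\mbox{ is an $n$-tree in }Y\Big\}.\]
\end{definition}

Quantities of this type, and their duality with Szlenk derivations, are well known; see Godefroy, Kalton and Lancien \cite{GKL01} and Causey \cite{Ca18}. We prove the few facts that we need. An operator of norm at most one maps $n$-trees to $n$-trees, so
\begin{equation}\label{eq:ideal}
a_n(U_1UU_2)\le\|U_1\|\cdot a_n(U)\cdot\|U_2\|.
\end{equation}
If $U$ takes values in a $c_0$-sum and $F$ is a nonempty finite set of coordinates, then
\begin{equation}\label{eq:max}
a_n(\pi_FU)=\max_{\gamma\in F}a_n(\pi_\gamma U).
\end{equation}

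\begin{lemma}\label{potential}
Let $U\colon Y\to C(K)$ be an operator, let $\eps\ge0$, and let $\vf\colon K\to[0,c]$ be any function. Suppose that every $x\in K$ has a neighbourhood $O$ such that
\[\|U^\ast\delta_z-U^\ast\delta_x\|\le\eps+\vf(z)-\vf(x)\quad\mbox{for all }z\in O.\]
Then $a_n(U)\le c+n\eps$ for every $n$.
\end{lemma}

\begin{proof}
Let $(y_u)$ be an $n$-tree and write $f_u=Uy_u$. For $s\in\Seq_n$ pick $x_s\in K$ at which $|\sum_pf_{s|p}|$ attains its maximum. For shorter sequences $u$, including the empty one, define $x_u=\lim_{l\to\cU}x_{u\cat l}$ by downward recursion. Put $c_p=\Lim_s\vf(x_{s|p})$ for $0\le p\le n$.

Fix $1\le p\le n$. Taking the $n-p$ innermost limits and using the continuity of the functions $f_u$, we get
\[\Lim_s|f_{s|p}(x_s)|=\Lim_s|f_{s|p}(x_{s|p})|.\]
Let $u\in\Seq_{p-1}$. Then $f_{u\cat l}(x_u)\to0$ as $l\to\infty$, and $x_{u\cat l}\to x_u$ along $\cU$. Hence
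\[\lim_{l\to\cU}|f_{u\cat l}(x_{u\cat l})|\le\lim_{l\to\cU}\|U^\ast\delta_{x_{u\cat l}}-U^\ast\delta_{x_u}\|\le\eps+\lim_{l\to\cU}\vf(x_{u\cat l})-\vf(x_u).\]
Taking the remaining limits, we obtain $\Lim_s|f_{s|p}(x_s)|\le\eps+c_p-c_{p-1}$. Summation over $p$ gives $\Lim_s\|\sum_pf_{s|p}\|\le n\eps+c_n-c_0\le n\eps+c$.
\end{proof}

\begin{lemma}\label{finite}
The space $C(\omega^\omega)$ is isomorphic to a $c_0$-sum $W$ such that $\sup_na_n(\pi_\gamma)<\infty$ for every coordinate $\gamma$.
\end{lemma}

\begin{proof}
The interval $[0,\omega^\omega)$ is the disjoint union of the compact open sets $K_1=[0,\omega]$ and $K_h=(\omega^{h-1},\omega^h]$ for $h\ge2$. Thus $C(\omega^\omega)$ is isomorphic to the $c_0$-sum of the spaces $C(K_h)$, $h\ge0$, where $K_0$ is a singleton. Every $x\in K_h$ has rank $\rho(x)\le h$, and it has a neighbourhood in which all other points have smaller rank. So Lemma \ref{potential} applies to $\pi_h$ with $\eps=0$ and $\vf=2(h-\rho)$, and it gives $a_n(\pi_h)\le2h$.
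\end{proof}

\section{A semigroup of random blocks}\label{semi}

We now describe a Markov process which, at random moments, cuts a finite sequence into many consecutive blocks and retains one of them, chosen at random. Random choices of a related kind were used by Alspach \cite{Al97} to build surjective operators on $C(\omega^\alpha)$ that preserve no copy of that space.

Define two increasing sequences of integers by
\[m_0=2,\qquad n_k=m_k^{8m_k},\qquad m_{k+1}=n_k^2.\]
For $d\ge1$ consider the countable compact space
\[D_d=\{x\in[0,\omega]^d\colon x_1\le x_2\le\ldots\le x_d\}.\]
Given a sequence $u$ in $\omega$ of length at most $d$, let $O_d(u)$ be the clopen set of those $x\in D_d$ that begin with $u$. For $x\in D_d$ let $|x|$ be the number of finite entries of $x$, and put $O(x)=O_d(x_1,\ldots,x_{|x|})$. Then $O(x)$ is a neighbourhood of $x$, and $|z|>|x|$ for all $z\in O(x)\sm\{x\}$. If $|x|<d$, then $x$ is a limit of points $z$ with $|z|=|x|+1$. So the rank of $x$ is $d-|x|$.

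Fix $k\in\omega$ and write $m=m_k$. Let $M_k$ be the disjoint union of the spaces $D_{m^i}$ for $0\le i\le8m$. If $i\ge1$, then every $x\in D_{m^i}$ is the concatenation of $m$ blocks $x^{[1]},\ldots,x^{[m]}\in D_{m^{i-1}}$, which depend continuously on $x$. Define a Markov operator $R_k$ on $C(M_k)$ by
\[R_kf(x)=\frac1m\sum_{j=1}^mf(x^{[j]})\quad\mbox{for }x\in D_{m^i},\ 1\le i\le 8m,\]
and by $R_kf(x)=f(\omega)$ for $x\in D_1=[0,\omega]$.

For the rest of the section fix an infinite set $A\sub\omega$. Let $K_A$ be the one-point compactification of the disjoint union of the spaces $M_k$, $k\in A$. The point $\infty$ has rank $\omega$, and all other points have finite rank. For $f\in C(K_A)$ put $T_tf(\infty)=f(\infty)$ and
\begin{equation}\label{eq:T}
(T_tf)|M_k=e^{-tm_k}\sum_{l=0}^\infty\frac{(tm_k)^l}{l!}R_k^l(f|M_k),\qquad k\in A.
\end{equation}
On each $C(M_k)$ this is the norm continuous Markov semigroup $\exp(tm_k(R_k-I))$. The space $C(K_A)$ is the sum of the constants, which are fixed by $T_t$, and of the $c_0$-sum of the spaces $C(M_k)$, on which $T_t$ acts coordinatewise. Hence $(T_t)$ is a semigroup of Markov operators on $C(K_A)$.

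We first show that the operators $T_t^{(N)}$ on $C(K_A^N)$, see Section \ref{p:semi}, are small.

\begin{lemma}\label{upper}
Let $t>0$ and $N\ge1$. Then
\begin{enumerate}[(a)]
\item $a_n(T_t^{(N)})/n\to0$ as $n\to\infty$;
\item if $\omega\sm A$ is infinite, then $a_{n_k}(T_t^{(N)})/m_k\to0$ as $k\to\infty$ along $\omega\sm A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $q\in\omega$ and put
\[\eps=\frac{4+2/t}{m_q},\qquad b=\max\big(\{1\}\cup\{n_k\colon k\in A,\ k<q\}\big).\]
Define $\vf\colon K_A\to[0,2+2b]$ by $\vf(\infty)=0$ and, for $x\in D_d\sub M_k$,
\[\vf(x)=\begin{cases}2+2|x|&\mbox{if }k<q,\\ 2+2|x|/d&\mbox{if }k\ge q.\end{cases}\]
Write $\mu_x=T_t^\ast\delta_x$ and $O(\infty)=K_A$. We claim that
\begin{equation}\label{eq:pot}
\|\mu_z-\mu_x\|\le\eps+\vf(z)-\vf(x)\quad\mbox{for all }x\in K_A\mbox{ and }z\in O(x).
\end{equation}
We may assume that $z\neq x$. If $x=\infty$, or if $x\in M_k$ with $k<q$, then $\vf(z)-\vf(x)\ge2$ and \eqref{eq:pot} is clear.

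Let $x\in D_d\sub M_k$ with $k\ge q$, and write $m=m_k$. Suppose first that $d>1$. The sequences $x$ and $z$ differ only at the positions $p$ with $|x|<p\le|z|$. This interval meets at most $(|z|-|x|)m/d+2$ of the $m$ blocks of length $d/m$. Therefore
\[\|R_k^\ast\delta_z-R_k^\ast\delta_x\|\le\frac2m\Big(\frac{(|z|-|x|)m}{d}+2\Big)=\vf(z)-\vf(x)+\frac4m.\]
The same bound holds for $d=1$, since then the left-hand side is zero. As $\|R_k\|=1$, formula \eqref{eq:T} gives
\[\|\mu_z-\mu_x\|\le2e^{-tm}+\|R_k^\ast\delta_z-R_k^\ast\delta_x\|.\]
Now \eqref{eq:pot} follows from $e^{-tm}\le1/(tm)$ and $m\ge m_q$.

For probability measures we have $\|\bigotimes_r\mu_{z_r}-\bigotimes_r\mu_{x_r}\|\le\sum_r\|\mu_{z_r}-\mu_{x_r}\|$. So Lemma \ref{potential} applies to $T_t^{(N)}$, with the function $\vf(x_1)+\ldots+\vf(x_N)$ and the constant $N\eps$. It yields
\begin{equation}\label{eq:upper}
a_n(T_t^{(N)})\le N\Big(2+2b+\frac{n(4+2/t)}{m_q}\Big)\quad\mbox{for every }n.
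\end{equation}
Dividing by $n$ and letting first $n\to\infty$ and then $q\to\infty$, we get (a). If $k\ge1$ and $k\notin A$, take $q=k+1$. Then $b\le n_{k-1}$, and \eqref{eq:upper} gives
\[a_{n_k}(T_t^{(N)})\le N\Big(2+2n_{k-1}+\frac{4+2/t}{n_k}\Big).\]
This proves (b), because $m_k=n_{k-1}^2$.
\end{proof}

The next lemma works in the opposite direction. With $S_0$ as in \eqref{eq:S}, put
\begin{align*}
\cF_A&=\{f\in C(K_A)\colon0\le f\le1,\ \max f=1\},\\
\cG_A&=\{f\in C(K_A)\colon0\le f\le1,\ \max S_0^2f\ge1/2\}.
\end{align*}

\begin{lemma}\label{lower}
For every operator $U$ defined on $C(K_A)$ and every $k\in A$,
\[\inf_{f\in\cF_A}\|Uf\|\le\frac{a_{n_k}(U)}{n_k}\qquad\mbox{and}\qquad\inf_{f\in\cG_A}\|Uf\|\le\frac{a_{n_k}(U)}{m_k}.\]
\end{lemma}

\begin{proof}
Write $m=m_k$ and $n=n_k=m^{8m}$. All the sets $D_{m^i}$ below are those contained in $M_k$.

Let $1\le i\le8m$ and $u\in\Seq_p$, where $1\le p\le n$. Let $r\ge0$ be the largest multiple of $m^i$ that is smaller than $p$, and let $y^i_u\in C(K_A)$ be the characteristic function of $O_{m^i}(u_{r+1},\ldots,u_p)$. If only the last entry of $u$ varies, these sets are pairwise disjoint. Hence $(y_u^i)_u$ is an $n$-tree. For $s\in\Seq_n$ put
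\[f_s^i=m^{-i}\sum_{p=1}^ny^i_{s|p}.\]
Cut $s$ into consecutive blocks of length $m^i$ and call them the \emph{$i$-blocks} of $s$. For $x\in D_{m^i}$, the number $m^if_s^i(x)$ counts the nonempty initial segments of $i$-blocks with which $x$ begins. Distinct $i$-blocks have distinct first entries, so at most one block contributes to this count. Thus $0\le f_s^i\le1$, the function $f_s^i$ vanishes outside $D_{m^i}$, and it equals $1$ at every $i$-block of $s$.

In particular $f_s^{8m}\in\cF_A$ for every $s$, while $\Lim_s\|Uf_s^{8m}\|\le a_n(U)/n$. This gives the first inequality.

For the second one, put
\[y_u=\sum_{i=1}^{8m}m^{1-i}y_u^i,\qquad f_s=\sum_{i=1}^{8m}f_s^i=\frac1m\sum_{p=1}^ny_{s|p}.\]
The sets $D_{m^i}$ are pairwise disjoint, so $(y_u)$ is an $n$-tree and $0\le f_s\le1$. Consequently $\Lim_s\|Uf_s\|\le a_n(U)/m$, and it remains to check that $f_s\in\cG_A$.

Regard $s$ as a point of $D_n$. For $0\le l<8m$, the probability measure $(R_k^\ast)^l\delta_s$ is carried by the $(8m-l)$-blocks of $s$, so $R_k^lf_s(s)=1$. By \eqref{eq:T}, the number $T_tf_s(s)$ is therefore at least the probability that a Poisson variable with mean $tm$ is smaller than $8m$. By Markov's inequality,
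\[T_tf_s(s)\ge1-t/8\ge1/2\quad\mbox{for }0\le t\le4.\]
Since $S_0^2=\int_1^2\!\int_1^2T_{t+u}\;{\rm d}t\,{\rm d}u$, we conclude that $S_0^2f_s(s)\ge1/2$.
\end{proof}

\section{The final construction}\label{final}

Let $A\sub\omega$ be infinite. For $N\ge1$ put $Z_N=c_0(C(K_A^N))$, and let $P_N$ and $J_N$ be the operators given by Proposition \ref{proj} for the semigroup $(T_t^{(N)})$. Define
\[W_A=\Big(\bigoplus_{N\ge1}Z_N\Big)_{c_0},\qquad X_A=\Big(\bigoplus_{N\ge1}P_N[Z_N]\Big)_{c_0}.\]
Then $X_A$ is the range of a projection on $W_A$ of norm at most $27$.

We regard $W_A$ as a $c_0$-sum indexed by the pairs $\gamma=(N,i)$ with $N\ge1$ and $i\in\omega$, whose summand at $(N,i)$ is $C(K_A^N)$. Consider the one-point compactification of the corresponding disjoint union of the spaces $K_A^N$. The rank of a point in a finite product is the natural sum of the ranks of its coordinates, so the largest rank in $K_A^N$ is $\omega\cdot N$. Hence the derived set of order $\omega^2$ of this compactification consists of the added point alone, and the compactification is homeomorphic to $L=[0,\omega^{\omega^2}]$. In this way $W_A$ becomes the hyperplane of $C(L)$ formed by the functions vanishing at $\omega^{\omega^2}$.

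By Proposition \ref{proj}(ii) and \eqref{eq:ideal}, for every $\gamma=(N,i)$ there is a constant $c_\gamma$ such that
\begin{equation}\label{eq:coord}
a_n(\pi_\gamma|X_A)\le c_\gamma\cdot a_n\big(T^{(N)}_{4^{-i}}\big)\quad\mbox{for every }n.
\end{equation}
All the non-embedding assertions of Theorem \ref{main} come from the following result.

\begin{proposition}\label{key}
Let $W=(\bigoplus_{\gamma\in\Gamma}W_\gamma)_{c_0}$ be any $c_0$-sum of Banach spaces.
\begin{enumerate}[(a)]
\item Let $U\colon W_A\to W$ be an operator such that $a_n(\pi_\gamma U)/n\to0$ for every $\gamma\in\Gamma$. Then $U$ is not an embedding.
\item Let $U\colon X_A\to W$ be an operator and let $A'\sub A$ be an infinite set such that $a_{n_k}(\pi_\gamma U)/m_k\to0$ along $k\in A'$ for every $\gamma\in\Gamma$. Then $U$ is not an embedding.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\|U\|\le1$. Fix $N\ge1$. For $r\le N$ define $e_r\colon C(K_A)\to C(K_A^N)$ by $e_rf(x_1,\ldots,x_N)=f(x_r)$. Note that $T_t^{(N)}e_r=e_rT_t$ and that
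\begin{equation}\label{eq:sum}
\max(e_1g_1+\ldots+e_Ng_N)=\max g_1+\ldots+\max g_N
\end{equation}
for all $g_1,\ldots,g_N\in C(K_A)$.

(a) Let $V_rf\in W_A$ have $e_rf$ at the coordinate $(N,0)$ and zero elsewhere. For every finite $F\sub\Gamma$ we have $a_n(\pi_FUV_r)/n\to0$, by \eqref{eq:ideal} and \eqref{eq:max}. So Lemma \ref{lower} gives $\inf_{f\in\cF_A}\|\pi_FUV_rf\|=0$. Lemma \ref{hump}, applied to the sets $H_r=UV_r[\cF_A]$, provides $f_1,\ldots,f_N\in\cF_A$ such that $w=\sum_rV_rf_r$ satisfies $\|Uw\|\le2$. But $\|w\|=N$ by \eqref{eq:sum}. As $N$ is arbitrary, $U$ is not an embedding.

(b) This time let $V_r=J_Ne_r$, considered as an operator into the $N$-th summand of $X_A$. Then $\|V_r\|\le27$. For every finite $F\sub\Gamma$ we have $a_{n_k}(\pi_FUV_r)/m_k\to0$ along $A'$. So Lemma \ref{lower} gives $\inf_{f\in\cG_A}\|\pi_FUV_rf\|=0$. By Lemma \ref{hump} there are $f_1,\ldots,f_N\in\cG_A$ such that $w=\sum_rV_rf_r\in X_A$ satisfies $\|Uw\|\le54$.

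By Proposition \ref{proj}(iii) and the identity $T_t^{(N)}e_r=e_rT_t$, the coordinate of $w$ at $(N,0)$ is $\sum_re_rS_0^2f_r$. Hence $\|w\|\ge N/2$ by \eqref{eq:sum}, and again $U$ is not an embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) The map $f\mapsto f-f(\omega^{\omega^2})$ is a projection of norm $2$ from $C(L)$ onto $W_A$. So $X_A$ is the range of a projection on $C(L)$ of norm at most $54$; let $Y$ be its kernel. The Bessaga--Pe\l czy\'nski theorem implies that $C(L)\simeq c_0(C(L))$, whence
\[C(L)\simeq c_0(X_A\oplus Y)\simeq c_0(X_A\oplus Y)\oplus X_A\simeq C(L)\oplus X_A.\]

(ii) An embedding of $C(L)$ into $X_A$ would restrict to an embedding $U\colon W_A\to W_A$ with values in $X_A$. By \eqref{eq:ideal}, \eqref{eq:coord} and Lemma \ref{upper}(a), we would have $a_n(\pi_\gamma U)/n\to0$ for every $\gamma$. This contradicts Proposition \ref{key}(a).

Now let $W\simeq C(\omega^\omega)$ be the $c_0$-sum from Lemma \ref{finite}, and let $U\colon X_A\to W$ be any operator. For every $\gamma$ the sequence $(a_n(\pi_\gamma U))_n$ is bounded. By Proposition \ref{key}(b) with $A'=A$, the operator $U$ is not an embedding.

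(iii) If $X_A\simeq C(K)$, then $K$ is metrizable, since $X_A$ is separable. Both alternatives of Lemma \ref{p:1} are ruled out by (ii), so $X_A$ is not a $C$-space. By Theorem \ref{p:2}, it is not isomorphic to a Banach lattice.

(iv) Let $A'=A\sm B$ be infinite and let $U\colon X_A\to X_B\sub W_B$ be an operator. Apply \eqref{eq:coord} and Lemma \ref{upper}(b) with $B$ in place of $A$. Together with \eqref{eq:ideal}, they show that $a_{n_k}(\pi_\gamma U)/m_k\to0$ along $A'$ for every coordinate $\gamma$ of $W_B$. By Proposition \ref{key}(b), $U$ is not an embedding.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
Part (a) follows from Lemma \ref{p:1} and Benyamini's theorem, quoted as (3) in the introduction. For (b), use Lemma \ref{p:1} and Theorem \ref{main}, letting $A$ range over an almost disjoint family of $\con$ many infinite subsets of $\omega$.
\end{proof}

\section{An application to complemented subspaces of $L_1$}\label{lone}

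It has been conjectured that every infinite-dimensional complemented subspace of $L_1[0,1]$ is isomorphic to $\ell_1$ or to $L_1[0,1]$, see \cite{HT}. The $\ell_1$-version of Proposition \ref{proj} disproves this.

\begin{theorem}\label{l1}
There is a complemented subspace $Y$ of $L_1[0,1]$ which contains a copy of $\ell_2$ but no copy of $L_1[0,1]$. In particular, $Y$ is not isomorphic to an $L_1$-space, nor to any other Banach lattice.
\end{theorem}

Here a well-known semigroup suffices. Let $\Omega=\{-1,1\}^\omega$ carry its Haar measure, and let $T_t$ be the convolution on $L_1(\Omega)$ with the product probability measure whose coordinates have mean $e^{-t}$. Then $T_t$ multiplies each Walsh function of degree $d$ by $e^{-td}$, so $(T_t)$ is a semigroup on $L_1(\Omega)$. Bonami's hypercontractive inequality \cite{Bo70} states that
\begin{equation}\label{eq:bonami}
\|T_tf\|_2\le\|f\|_p\quad\mbox{for }p=1+e^{-2t}.
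\end{equation}
These convolutions were studied by Rosenthal \cite{Ro76}, and it is known that for $t>0$ they preserve no copy of $L_1$. We need this fact in the following form, which is in the spirit of Enflo and Starbird \cite{ES79}. Let $\cI_n$ be the partition of $[0,1]$ into dyadic intervals of length $2^{-n}$.

\begin{lemma}\label{square}
For every operator $V\colon L_1[0,1]\to L_1(\Omega)$ and every $t>0$,
\[\lim_{n\to\infty}\Big\|\Big(\sum_{I\in\cI_n}|T_tV\chi_I|^2\Big)^{1/2}\Big\|_1=0.\]
\end{lemma}

\begin{proof}
We may assume that $\|V\|\le1$. The functions $\sum_{I\in\cI_n}|V\chi_I|$ increase with $n$ and have integrals at most $1$, so their supremum $h$ is integrable. Fix $c>0$ and write $V\chi_I=v_I+w_I$, where $v_I=\chi_{\{h\le c\}}\cdot V\chi_I$. With $p=1+e^{-2t}$ we have
\[\|v_I\|_p^p\le c^{p-1}2^{-n}\ \mbox{ for }I\in\cI_n,\qquad\sum_{I\in\cI_n}\|w_I\|_1\le\int_{\{h>c\}}h.\]
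By the triangle inequality and \eqref{eq:bonami}, the norm in question is at most
\[\Big(\sum_{I\in\cI_n}\|T_tv_I\|_2^2\Big)^{1/2}+\sum_{I\in\cI_n}\|T_tw_I\|_1\le c^{1-1/p}\,2^{n(1/2-1/p)}+\int_{\{h>c\}}h.\]
Since $p<2$, it remains to let $n\to\infty$ and then $c\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{l1}]
The space $Z=\ell_1(L_1(\Omega))$ is isometric to $L_1[0,1]$. Let $P$ and $J$ be given by Proposition \ref{proj}, and put $Y=P[Z]$.

By Khintchine's inequality, the coordinate functions on $\Omega$ span a copy $H$ of $\ell_2$ in $L_1(\Omega)$. For $f\in H$ we have $(Jf)_0=S_0^2f=(e^{-1}-e^{-2})^2f$. Thus $J$ embeds $H$ into $Y$.

Suppose that an operator $U\colon L_1[0,1]\to Y$ satisfies $\|Uf\|\ge\|f\|$ for all $f$. Let $U_i\colon L_1[0,1]\to L_1(\Omega)$ be its coordinates, and put
\[\sigma_{i,n}=\Big\|\Big(\sum_{I\in\cI_n}|U_i\chi_I|^2\Big)^{1/2}\Big\|_1,\qquad b_i=\sup_n\sum_{I\in\cI_n}\|U_i\chi_I\|_1.\]
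Clearly $\sigma_{i,n}\le b_i$. The sums defining $b_i$ increase with $n$, so $\sum_ib_i\le\|U\|$. By Proposition \ref{proj}(ii) we have $U_i=T_{4^{-i}}G_iU$, so Lemma \ref{square} gives $\lim_n\sigma_{i,n}=0$ for every $i$. By dominated convergence, $\sum_i\sigma_{i,n}\to0$. On the other hand, averaging over all choices of signs $\eps_I=\pm1$, we get for every $n$
\[1\le\mathbb E\Big\|U\sum_{I\in\cI_n}\eps_I\chi_I\Big\|=\sum_i\int_\Omega\mathbb E\Big|\sum_{I\in\cI_n}\eps_IU_i\chi_I\Big|\le\sum_i\sigma_{i,n}.\]
This contradiction shows that $L_1[0,1]$ does not embed into $Y$.

An infinite-dimensional separable $L_1$-space is isomorphic to $L_1[0,1]$ or to $\ell_1$, and $\ell_1$ contains no copy of $\ell_2$. So $Y$ is not isomorphic to an $L_1$-space. By Theorem \ref{p:2}, it is not isomorphic to a Banach lattice.
\end{proof}

\end{document}
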